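# A logarithmic weak type (1,1) bound for the Hardy–Littlewood maximal function, and endpoint variation inequalities in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centered Hardy–Littlewood maximal operator over Euclidean balls in $\mathbb R^n$ has weak type $(1,1)$ constant $O(\log n)$. The best previous bound was $O(\sqrt n\log n)$. The logarithmic bound also holds for the $q$-variation of the ball averages, $q>2$. We obtain dimension-free weak type $(1,1)$ bounds for the maximal operator over dyadic radii and for the $q$-variation of the sharply truncated vector Riesz transform. The proofs rest on a nonlinear energy estimate for the Euler–Poisson–Darboux equation.

## 1. Introduction

For $f\in L^1(\mathbb R^n)$ and $r>0$ put

$$
A_rf(x)=\frac1{|B(x,r)|}\int_{B(x,r)}f,\qquad 
R_rf(x)=\frac{\Gamma(\frac{n+1}2)}{\pi^{(n+1)/2}}\int_{|y|>r}\frac{y}{|y|^{n+1}}f(x-y)\,dy,
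$$

and let $Mf=\sup_{r>0}A_r|f|$. The $q$-variation of a scalar or vector family is

$$
V_q(y;I)=V_q(y_t:t\in I)=\sup_{t_0<\dots<t_N\text{ in }I}\Big(\sum_i|y_{t_{i+1}}-y_{t_i}|^q\Big)^{1/q},
$$

where $|\cdot|$ is the Euclidean norm. We omit $I$ when it is the whole parameter range. We write $\|g\|_{1,\infty}=\sup_{\lambda>0}\lambda|\{|g|>\lambda\}|$.

### Previous results

For $q>2$, the operators $V_q(A_rf)$ and $V_q(R_rf)$ are of weak type $(1,1)$. This is due to Jones, Rosenblatt and Wierdl [JRW] and to Campbell, Jones, Reinhold and Wierdl [CJRW]. Ma, Torrea and Xu [MTX] proved weighted and vector-valued versions. These proofs use the Calderón–Zygmund decomposition and give constants that grow at least exponentially in $n$. For $1<p<\infty$ there are dimension-free $L^p$ bounds for variations and maximal truncations [BMSW, GT, KWZ].

At $p=1$, the dependence on $n$ is an old problem even for $M$.

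* Stein and Strömberg [StS] proved the bound $O(n)$ in 1983 and asked whether a dimension-free bound holds; see also [St2]. Spector and Stockdale [SpS] recently obtained $O(\sqrt n\log n)$. They prove $O(\log n)$ for the heat maximal operator and then lose $\sqrt n$ in a pointwise comparison, which they note is sharp.
* For dyadic radii, the known bound is $O(\log n)$ [MS, NT].
* For cubes in place of balls, the constant is unbounded [Al], and is at least $cn^{1/4}$ [IS].
* For the untruncated Riesz transforms, Janakiraman [Ja] proved $O(\log n)$. Ouyang, Spector and Stockdale [OSS] recently proved a dimension-free bound for the untruncated vector transform.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for all $n\ge1$ and $f\in L^1(\mathbb R^n)$,*

$$
\text{(a)}\quad \|Mf\|_{1,\infty}\le C\log(n+1)\,\|f\|_1,
\qquad
\text{(b)}\quad \Big\|\sup_{k\in\mathbb Z}A_{2^k}|f|\Big\|_{1,\infty}\le C\|f\|_1 .
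$$

**Theorem 2.** *For each $q>2$ there is $C_q$ such that, for all $n\ge1$ and $f\in L^1(\mathbb R^n)$,*

$$
\|V_q(A_rf:r>0)\|_{1,\infty}\le C_q\log(n+1)\,\|f\|_1 .
$$

**Theorem 3.** *For each $q>2$ there is $C_q$ such that, for all $n\ge1$ and $f\in L^1(\mathbb R^n)$,*

$$
\|V_q(R_rf:r>0)\|_{1,\infty}\le C_q\|f\|_1 .
$$

*In particular, $\sup_{r>0}|R_rf|$ satisfies a dimension-free weak type $(1,1)$ inequality.*

If $\varphi\ge0$ is radial and decreasing, then $V_q(\varphi_t*f)\le\|\varphi\|_1V_q(A_rf)$ pointwise [MTX]. So Theorem 2 also upgrades the heat maximal bound of [SpS] to a variation bound. Theorem 3 contains the theorem of [OSS], apart from the value of the constant, and its proof is independent of theirs.

We do not decide whether the logarithm in Theorem 1(a) can be removed. It enters only in Lemma 7.

### Method

In the variable $s=\log r$, ball averages solve a wave equation with damping coefficient $n$. We smooth them in $s$ at scale $1/n$, which costs only a constant factor in the maximal function. For the smoothed averages, the damping is strong enough to give an energy estimate controlled by $\|f\|_1$ (Proposition 5). This is the main new step. It is a hyperbolic counterpart of the truncation estimates for parabolic equations with $L^1$ data [BG].

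It follows that the smoothed averages, truncated at height about $1$, solve a heat equation with a small error. The source term is integrable and bounded by $O(n)$. An $L^p$ estimate with $p=1+1/\log n$ then gives Theorem 1(a).

## 2. Preliminaries

Fix $q>2$. The notation $\lesssim$ allows constants depending only on $q$. In Section 3 and Proposition 8 the constants are absolute.

Let $H_t=e^{t\Delta}$. We use the unitary Fourier transform, normalized so that $H_t$ has multiplier $e^{-t|\xi|^2}$. We use four known results.

* **(K1)** For every finite filtration, $g\mapsto V_q(\mathbb E[g|\mathcal F_k]:k)$ is of weak type $(1,1)$ and bounded on $L^3$, with constants depending only on $q$ [Le, PX]. This extends to $\sigma$-finite filtrations by partitioning the space into sets of finite measure from the coarsest $\sigma$-algebra.
* **(K2)** $\|\sup_{t>0} t^{-1}\int_0^tH_\tau|g|\,d\tau\|_{1,\infty}\le C\|g\|_1$ with $C$ absolute [DS, VIII.7].
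* **(K3)** The vector Riesz transform $R$, with multiplier $-i\xi/|\xi|$, is bounded on $L^p$ for $1<p<\infty$, with a bound independent of $n$ [St1].
* **(K4)** In each fixed dimension, $M$, $V_q(A_r\,\cdot)$ and $V_q(R_r\,\cdot)$ are of weak type $(1,1)$ [JRW, CJRW, MTX].

The next lemma is the standard application of Rota's dilation [Ro]; compare [JR].

**Lemma 4.** *For $1<p\le2$, we have $\|V_q(H_tg:t>0)\|_p\lesssim(p-1)^{-1}\|g\|_p$.*

*Proof.* By (K1) and Marcinkiewicz interpolation, martingale variation has $L^p$ norm $\lesssim(p-1)^{-1}$. Let $X_t$ be Brownian motion with generator $\Delta$, started from Lebesgue measure. Then

$$H_tg(X_t)=\mathbb E[g(X_0)\mid X_\tau,\ \tau\ge t]$$

is a reverse martingale, and $H_{2t}g(x)=\mathbb E_x[H_tg(X_t)]$. Jensen's inequality gives the claim for finite sets of times. Monotone convergence completes the proof. ∎

We also need two elementary inequalities. If $(t_j)_{j\in\mathbb Z}$ increases from $0$ to $\infty$, the usual splitting into long and short variations (see [JSW]) gives

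$$
V_q(y)\lesssim V_q(y(t_j):j\in\mathbb Z)+\Big(\sum_jV_q(y;[t_j,t_{j+1}])^q\Big)^{1/q}. \tag{2.1}
$$

For a vector-valued $C^1$ function $z$ on an interval $I$,

$$
V_2(z;I)^2\le4\int_I|z||z'|. \tag{2.2}
$$

Indeed, $|\alpha-\beta|^2\le2\big||\alpha|\alpha-|\beta|\beta\big|$ for vectors $\alpha,\beta$, and $|(|z|z)'|\le2|z||z'|$.

**Reductions.** By (K4) we may assume $n\ge n_0$, where $n_0\ge2000$ is a large absolute constant. The kernels of $A_r$ and $R_r$ are bounded, so convergence of $f$ in $L^1$ gives pointwise convergence of $A_rf$ and $R_rf$. By sublinearity and Fatou's lemma we may therefore assume

$$0\le f\in C_c^\infty(\mathbb R^n).$$

Put $\mathfrak m=\|f\|_1$. By homogeneity, it suffices to prove each weak type bound at a single level depending only on $q$.

## 3. The energy estimate

For $s\in\mathbb R$, let $a(s,x)=A_{e^s}f(x)$, and let $S(s,x)$ be the mean of $f$ over $\partial B(x,e^s)$. Let $d\theta$ be normalized surface measure. Polar coordinates and the divergence theorem give

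$$
a_s+na=nS,\qquad e^s\nabla a=n\int_{S^{n-1}}\theta f(x+e^s\theta)\,d\theta,\qquad e^{2s}\Delta a=nS_s. \tag{3.1}
$$

Here $\nabla$ and $\Delta$ act in $x$. In particular $e^s|\nabla a|\le a_s+na$, and $a$ solves the Euler–Poisson–Darboux equation

$$a_{ss}+na_s=e^{2s}\Delta a.$$

Define

$$
P_Kh(s)=K\int_0^\infty e^{-K\sigma}h(s+\sigma)\,d\sigma,\qquad Dh=(h_s,e^s\nabla h).
$$

The operator $P_K$ commutes with $\partial_s$, and $\partial_sP_K=K(P_K-1)$. Throughout the paper,

$$T=n/8,\qquad v=P_Ta .$$

**Pointwise bounds.** Let $K\ge T$ and $u=P_Ka$. Then

$$
u_s=K(u-a),\qquad -nu\le u_s\le Ku,\qquad e^s|\nabla u|\le u_s+nu. \tag{3.2}
$$

The last inequality and the lower bound for $u_s$ follow by averaging $e^s|\nabla a|\le a_s+na$. Hence

$$
|Du|\le2u_s+3nu,\qquad |Da|\le2a_s+3na. \tag{3.3}
$$

Taking $K=T$ gives

$$
a\le9v,\qquad |Dv|\lesssim nv,\qquad e^{-n\sigma}v(s)\le v(s+\sigma)\le e^{T\sigma}v(s)\quad(\sigma\ge0). \tag{3.4}
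$$

Moreover, $u\le18v$ for every $K\ge T$. If $K\le 2T$ then $u\le2v$, and if $K\ge2T$ then $u\le9P_Kv\le18v$.

**The equation for $u$.** Write $P=P_{K+2}$. The equation for $a$ gives

$$e^{2s}\Delta u=\tfrac K{K+2}P(a_{ss}+na_s).$$

Since $Ka=Ku-u_s$, we have $\frac K{K+2}Pa=u-\frac2{K+2}Pu$. Therefore

$$
u_{ss}+nu_s-e^{2s}\Delta u=E,\qquad E=2(P-1)u_s+\tfrac{2n}{K+2}Pu_s. \tag{3.5}
$$

Using $(P-1)u_s=\partial_sPu_s/(K+2)$, we can also write this as

$$
\nu u_s+\partial_s(u_s-\kappa Pu_s)=e^{2s}\Delta u, \tag{3.6}
$$

where

$$
\nu=\frac{nK}{K+2}\in[n-16,n],\qquad \kappa=\frac2{K+2}+\frac{2n}{(K+2)^2}\le\frac{144}n .
$$

**Decay.** Differentiate the formula $a=|B(0,1)|^{-1}\int_{B(0,1)}f(x+e^sy)\,dy$. For $k\le3$ and any multi-index $\alpha$, the $L^2_x$ and $L^\infty_x$ norms of $\partial_s^k\partial_x^\alpha a$ are $O(e^{(3-n/2)s})$ as $s\to+\infty$. As $s\to-\infty$, they are $O(1)$ if $k=0$ and $O(e^s)$ if $k\ge1$, and $a(s)\to f$ in $L^2$. The same statements hold for $u$.

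The constants in these bounds depend on $f$ and $n$. We use them only to know that the energies below are finite and that the integrations by parts are valid.

**The weight.** Put

$$
\phi(\lambda)=(1+\lambda)^{-3/2},\qquad \|h\|_\phi^2=\iint\phi(v)|h|^2\,dx\,ds .
$$

By (3.4), $\phi(v(s))^{1/2}\le e^{3T\sigma/4}\phi(v(s+\sigma))^{1/2}$ for $\sigma\ge0$. Minkowski's inequality then gives, for $L\ge T$,

$$
\|P_Lh\|_\phi\le\frac{L}{L-3T/4}\|h\|_\phi\le4\|h\|_\phi. \tag{3.7}
$$

Since $|E|\le2|u_s|+18|Pu_s|$, it follows that $\|E\|_\phi\le74\|u_s\|_\phi$.

**Proposition 5.** $\|Dv\|_\phi^2\le12\,n\,\mathfrak m$.

*Proof.* Take $K=T$ above. Set $X=\|e^s\nabla v\|_\phi^2$ and $Y=\|v_s\|_\phi^2$.

Let $\Phi''=\phi$ with $\Phi(0)=\Phi'(0)=0$. Then $0\le\Phi'(\lambda)\le\min(\lambda,2)$. Multiply (3.6) by $\Phi'(v)$ and integrate. Using (3.7), we get

$$
X=\nu\int\Phi(f)\,dx+\iint\phi(v)\,v_s\,(v_s-\kappa Pv_s)\le2n\mathfrak m+(1+4\kappa)Y\le2n\mathfrak m+\tfrac32Y. \tag{3.8}
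$$

Next multiply (3.5) by $\phi(v)v_s$. Integration by parts gives

$$
\iint\phi(v)v_sv_{ss}=-\frac12\iint\phi'(v)v_s^3
$$

and

$$
-\iint e^{2s}\phi(v)v_s\Delta v=\frac12\iint\phi'(v)v_s\,e^{2s}|\nabla v|^2-X .
$$

Thus

$$
nY=X+\frac12\iint\phi'(v)v_s\,\big(v_s^2-e^{2s}|\nabla v|^2\big)+\iint\phi(v)v_sE .
$$

We have $\phi'(v)=-\frac32\phi(v)/(1+v)$ and $-nv\le v_s\le Tv$. Hence

$$-\tfrac32T\phi(v)\le\phi'(v)v_s\le\tfrac32n\phi(v).$$

It follows that $nY\le X+\frac34nY+\frac34TX+74Y$, that is,

$$\Big(\frac n4-74\Big)Y\le\Big(1+\frac{3n}{32}\Big)X .$$

As $n\ge2000$, this gives $Y\le X/2$. Now (3.8) gives $X\le8n\mathfrak m$, and so $X+Y\le12n\mathfrak m$. ∎

## 4. Proof of Theorem 1

Fix a smooth, nondecreasing, concave function $\psi$ on $[0,\infty)$ with $\psi(\lambda)=\lambda$ on $[0,1]$ and $\psi$ constant on $[2,\infty)$. In this section $\nu,\kappa,P$ correspond to $K=T$. Put

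$$
w=\psi(v),\qquad b=v_s-\kappa Pv_s,
$$

$$
Z=-\frac{\psi'(v)\,b}{\nu},\qquad F=\frac{\psi''(v)}{2\nu}\big(v_sb-e^{2s}|\nabla v|^2\big).
$$

Regard these as functions of $t=e^{2s}/(2\nu)$ and $x$. Then $\partial_s=2t\partial_t$, and (3.6) with the chain rule gives

$$
\partial_t(w-Z)=\Delta w+F/t. \tag{4.1}
$$

Let $d\mu=dx\,dt/t=2\,dx\,ds$. Both $\psi'$ and $|\psi''|$ are $\lesssim\phi$, and $\|b\|_\phi\le2\|v_s\|_\phi$. So Proposition 5 gives

$$
\|t^{1/2}\nabla w\|_{L^2(\mu)}^2+\frac1n\|t\partial_tw\|_{L^2(\mu)}^2+n\|Z\|_{L^2(\mu)}^2+\|F\|_{L^1(\mu)}\lesssim\mathfrak m. \tag{4.2}
$$

By (3.4), $Pv\le\frac{T+2}2v$. Hence $|b|\le nv+144Pv\lesssim nv$. Since $F$ vanishes where $v>2$,

$$
\|F\|_\infty\lesssim n,\qquad\text{and so}\qquad\|F\|_{L^2(\mu)}^2\lesssim n\mathfrak m. \tag{4.3}
$$

For $0<t'\le t$, Duhamel's formula for $w-Z$ reads

$$
w(t)=H_{t-t'}w(t')+U(t',t)+N(t',t), \tag{4.4}
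$$

where

$$
U(t',t)=\int_{t'}^tH_{t-\tau}F(\tau)\frac{d\tau}\tau,
$$

$$
N(t',t)=Z(t)-H_{t-t'}Z(t')+\int_{t'}^t\Delta H_{t-\tau}Z(\tau)\,d\tau .
$$

By Plancherel and Cauchy–Schwarz,

$$
\Big\|\int_{t'}^t\Delta H_{t-\tau}g(\tau)\,d\tau\Big\|_2^2\le\int_{\mathbb R^n}\int_{t'}^t|\xi|^2e^{-(t-\tau)|\xi|^2}|\hat g(\tau,\xi)|^2\,d\tau\,d\xi. \tag{4.5}
$$

Integrating against $dt/t$ shows that this integral operator is a contraction on $L^2(\mu)$, even when $t'$ depends on $t$.

By (4.2) and averaging over $t_0\in[1,2]$, we can choose $t_j=2^jt_0$ so that

$$
\sum_{j\in\mathbb Z}\Big(t_j\|\nabla w(t_j)\|_2^2+n\|Z(t_j)\|_2^2\Big)\lesssim\mathfrak m. \tag{4.6}
$$

On $I_j=[t_j,t_{j+1}]$, write (4.4) with $t'=t_j$ as $w=L_j+U_j+N_j$, where $L_j(t)=H_{t-t_j}w(t_j)$. Define

$$
\Gamma=V_q(w(t_j):j\in\mathbb Z)+\Big(\sum_jV_2(L_j+N_j;I_j)^2\Big)^{1/2},
$$

$$
\Gamma_*=\Big(\sum_jV_q(U_j;I_j)^q\Big)^{1/q}.
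$$

**Lemma 6.** *We have $\Gamma\le\Gamma_1+\Gamma_2$ with $\|\Gamma_1\|_1+\|\Gamma_2\|_2^2\lesssim\mathfrak m$.*

*Proof.* **Short variations.** Let $\|\cdot\|_{(j)}$ be the norm of $L^2(I_j\times\mathbb R^n,\mu)$. Plancherel and (4.5) give

$$
\|t\partial_tL_j\|_{(j)}^2\lesssim t_j\|\nabla w(t_j)\|_2^2,\qquad
\|t\partial_tU_j\|_{(j)}\lesssim\|F\|_{(j)},
$$

$$
\|N_j\|_{(j)}\lesssim\|Z\|_{(j)}+\|Z(t_j)\|_2 .
$$

The first bound and (4.6) give $\sum_j\|V_1(L_j;I_j)\|_2^2\lesssim\mathfrak m$. Using $N_j=w-L_j-U_j$ together with (4.2), (4.3) and (4.6), we also get

$$
\sum_j\|N_j\|_{(j)}^2\lesssim\frac{\mathfrak m}n,\qquad\sum_j\|t\partial_tN_j\|_{(j)}^2\lesssim n\mathfrak m .
$$

By (2.2) and Cauchy–Schwarz, $\sum_j\|V_2(N_j;I_j)\|_2^2\lesssim\mathfrak m$.

**Long variation.** By (4.1),

$$\partial_t\big[H_t(w-Z)(t)\big]=\Delta H_t(2w-Z)+H_tF/t.$$

Since $w-Z\to0$ in $L^2$ as $t\to\infty$, it follows that

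$$
H_t(w-Z)(t)=\Theta(t)-\int_t^\infty H_\tau F(\tau)\frac{d\tau}\tau,\qquad
\hat\Theta(t,\xi)=\int_t^\infty(2\hat w-\hat Z)(\tau,\xi)\,d\pi_\xi(\tau).
$$

Here $d\pi_\xi(\tau)=|\xi|^2e^{-\tau|\xi|^2}d\tau$ is a probability measure on $(0,\infty)$.

Let $\beta(\xi)^2=\int|2\hat w-\hat Z|^2d\pi_\xi$. The density of $\pi_\xi$ is at most $\min(|\xi|^2,1/\tau)$, so (4.2) gives $\|\beta\|_2^2\lesssim\mathfrak m$. By Cauchy–Schwarz, $|\hat\Theta(0,\xi)|\le\beta(\xi)$ and

$$
|\hat\Theta(t,\xi)-e^{-t|\xi|^2}\hat\Theta(0,\xi)|^2\le e^{-t|\xi|^2}\big(1-e^{-t|\xi|^2}\big)\beta(\xi)^2 .
$$

Summing over $t=t_j$ yields

$$\|\Theta(0)\|_2^2+\sum_j\|\Theta(t_j)-H_{t_j}\Theta(0)\|_2^2\lesssim\mathfrak m.$$

Now write

$$
w(t_j)=H_{t_j}\Theta(0)-\int_{t_j}^\infty H_\tau F(\tau)\frac{d\tau}\tau+\rho_j, \tag{4.7}
$$

where

$$
\rho_j=(1-H_{t_j})w(t_j)+H_{t_j}Z(t_j)+\Theta(t_j)-H_{t_j}\Theta(0).
$$

By Lemma 4, the $q$-variation in $j$ of the first term of (4.7) has squared $L^2$ norm $\lesssim\mathfrak m$. The $1$-variation of the second term has $L^1$ norm at most $\|F\|_{L^1(\mu)}\lesssim\mathfrak m$. Finally, $V_q(\rho_j:j)\le2(\sum_j|\rho_j|^2)^{1/2}$. We have $\sum_j\|\rho_j\|_2^2\lesssim\mathfrak m$ by the estimate above, (4.6), and $\|(1-H_t)g\|_2^2\le t\|\nabla g\|_2^2$. ∎

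**Lemma 7.** *For $p=1+1/\log n$, we have $\|\Gamma_*\|_p^p\lesssim\mathfrak m\log n$.*

*Proof.* Since $1_{t\ge\tau}H_{t-\tau}g=H_{(t-\tau)_+}g-1_{t<\tau}\,g$, Minkowski's inequality gives

$$
V_q(U_j;I_j)\le\int_{I_j}\Big(|F(\tau)|+V_q(H_tF(\tau):t>0)\Big)\frac{d\tau}\tau .
$$

Use $p\le q$, Hölder's inequality on $I_j$, Lemma 4, and then (4.2) and (4.3):

$$
\|\Gamma_*\|_p^p\le\sum_j\|V_q(U_j;I_j)\|_p^p\lesssim(p-1)^{-p}\|F\|_{L^p(\mu)}^p\lesssim(\log n)^p\,n^{p-1}\,\mathfrak m .
$$

Here $n^{p-1}=e$ and $(\log n)^p\lesssim\log n$. ∎

**Proof of Theorem 1.** By (2.1), $V_q(w)\lesssim\Gamma+\Gamma_*$. The two lemmas and Chebyshev's inequality show that

$$
\Omega=\{x:V_q(w(\cdot,x))\le1/2\}\qquad\text{satisfies}\qquad|\Omega^c|\lesssim\mathfrak m\log n. \tag{4.8}
$$

Since $w\to0$ as $t\to\infty$, we have $w\le1/2$ on $\Omega$, and therefore $v=w$ there. Thus

$$
\sup_sv\le V_q(v)\le1/2\qquad\text{on }\Omega. \tag{4.9}
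$$

By (3.4), $Mf\le9/2$ on $\Omega$. Taking $q=3$ proves (a).

For (b), the radius $2^k$ corresponds to the time $4^k/(2\nu)$. Each $I_j$ contains at most one such time. Call it $\tau_j$ when it exists. Then

$$
w(\tau_j)\le\Gamma+|U_j(\tau_j)|,\qquad\sum_j\|U_j(\tau_j)\|_1\le\|F\|_{L^1(\mu)}\lesssim\mathfrak m .
$$

By Lemma 6, outside a set of measure $\lesssim\mathfrak m$ we have $w(\tau_j)\le1/2$ for all these $j$. At such points $A_{2^k}f\le9/2$ for all $k$. ∎

## 5. Proof of Theorem 2

Since $a=v-v_s/T$, it remains to bound the variation of $v_s/T$. For this we extend the energy estimate to scales finer than $1/n$.

**Proposition 8.** *For every $K\ge T$, we have $\|DP_Ka\|_\phi^2\lesssim K\mathfrak m$.*

*Proof.* Let $u=P_Ka$, and put

$$\chi(s,x)=n\int_s^{s+1/n}\phi(v(\sigma,x))\,d\sigma.$$

By (3.4), $v$ varies by a bounded factor on $s$-intervals of length $1/n$. Hence $\chi$ is comparable to $\phi(v)$, and

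$$
|D\chi|\lesssim n\chi,\qquad\frac{|D\chi|^2}\chi\lesssim\frac n{(1+v)^2}\int_s^{s+1/n}\phi(v)|Dv|^2\,d\sigma .
$$

From (3.2), (3.3) and $u\le18v$ we get $|Du|\lesssim Kv$. Integrating (3.3) gives $\int_J|Du|\,ds\lesssim\inf_Jv$ whenever $|J|=1/n$. Therefore $\int_J|Du|^2(1+v)^{-2}ds\lesssim K$. Fubini's theorem and Proposition 5 now give

$$
\iint\frac{|D\chi|^2}\chi|Du|^2\lesssim nK\|Dv\|_\phi^2\lesssim n^2K\mathfrak m. \tag{5.1}
$$

Set $X=\iint\chi e^{2s}|\nabla u|^2$, $Y=\iint\chi u_s^2$ and $\mathcal E=X+Y$. By (3.7), $\iint\chi E^2\lesssim Y$. Multiplying (3.5) by $\chi u_s$ gives

$$
nY=X+\frac12\iint\chi_s|Du|^2-\iint u_s\,e^{2s}\nabla\chi\cdot\nabla u+\iint\chi u_sE .
$$

By (5.1) and Cauchy–Schwarz,

$$
Y\lesssim\mathcal E/n+(\mathcal EK\mathfrak m)^{1/2}. \tag{5.2}
$$

Next let $d=u-v=u_s/K-v_s/T$, so that $|d|\le8(|u_s|+|v_s|)/n$. Multiplying (3.5) by $\chi d$ gives

$$
\begin{aligned}
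X-Y={}&\iint\chi\,(e^{2s}\nabla u\cdot\nabla v-u_sv_s)-\iint d\,(e^{2s}\nabla u\cdot\nabla\chi-u_s\chi_s)\\
&+\iint\chi d\,(E-nu_s).
\end{aligned}
$$

By $|D\chi|\lesssim n\chi$ and Proposition 5, each term on the right is $\lesssim\mathcal E^{1/2}(Y+n\mathfrak m)^{1/2}$ in absolute value. Hence $\mathcal E\lesssim Y+n\mathfrak m$. Together with (5.2), this gives

$$\mathcal E\lesssim\mathcal E/n+(\mathcal EK\mathfrak m)^{1/2}+n\mathfrak m.$$

The implied constant is absolute and $\mathcal E<\infty$. So $\mathcal E\lesssim K\mathfrak m$ if $n_0$ is large enough. ∎

**Proposition 9.** $\|V_q(T^{-1}Dv:s\in\mathbb R)\|_{1,\infty}\lesssim\mathfrak m\log n$.

*Proof.* For $j\ge0$ put $K_j=2^jT$, $u_j=P_{K_j}a$ and $z_j=Du_j/K_j$. We must estimate $V_q(z_0)$. Primes denote derivatives in $s$. From $u_j'=K_j(u_j-a)$ we get

$$
z_j'=\big(u_j',\,(1+K_j^{-1})e^s\nabla u_j\big)-Da,\qquad\text{so}\qquad|z_j'+Da|\le2K_j|z_j|. \tag{5.3}
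$$

On the set $\Omega$ of (4.8) we have $\phi(v)\gtrsim1$. So Proposition 8 gives

$$\int_\Omega K_j\int|z_j|^2\,ds\,dx\lesssim\mathfrak m.$$

After removing from $\Omega$ a set of measure $\lesssim\mathfrak m\sum_j(j+1)^{-2}$, we have

$$
K_j\int|z_j|^2\,ds\le(j+1)^2\qquad\text{for all }j\ge0. \tag{5.4}
$$

Fix a remaining point $x$. It suffices to show that $V_q(z_0)\lesssim1$ there. At this point $a$, $u_j$ and $|z_0|$ are bounded by absolute constants.

By (5.3), $|z_j'-z_{j+1}'|\lesssim K_j(|z_j|+|z_{j+1}|)$. Hence (2.2) and (5.4) give

$$
V_2(z_j-z_{j+1})\lesssim j+1. \tag{5.5}
$$

We next approximate $z_j$ uniformly by a function of controlled $2$-variation. Let $\delta=2^{-j}$, so that $n=8K_j\delta$. Let $\zeta=u_j-a$ be the first component of $z_j$. By (3.3),

$$|z_j|\le2\zeta+C\delta.$$

Also $a'=K_j\zeta-\zeta'$. So on the set $O=\{s:\zeta(s)>\delta\}$, (3.3) and (5.3) give

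$$
|z_j|\lesssim\zeta,\qquad|z_j'|\le CK_j\zeta-2\zeta' .
$$

The set $O$ is open and bounded, and $\zeta=\delta$ at the endpoints of each of its components. Thus $\int_O\zeta\zeta'=0$.

Fix a smooth $\vartheta:\mathbb R\to[0,1]$ with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. Put $\tilde z_j=\vartheta(\zeta/\delta)z_j$. Then

$$|z_j-\tilde z_j|\le C_02^{-j},\qquad |\tilde z_j'|\lesssim1_O|z_j'|,$$

with $C_0$ absolute. By (2.2) and (5.4),

$$
V_2(\tilde z_j)^2\lesssim\int_O\zeta|z_j'|\le\int_O\zeta\,(CK_j\zeta-2\zeta')\lesssim(j+1)^2 .
$$

So for each $j$, the function $z_0$ is uniformly within $C_02^{-j}$ of $z_0-z_j+\tilde z_j$. By (5.5), the latter has $2$-variation $\lesssim(j+1)^2$. Along any increasing sequence, the number of increments of $z_0$ larger than $4C_02^{-j}$ is therefore $\lesssim4^j(j+1)^4$. All increments are $\lesssim1$. Hence

$$V_q(z_0)^q\lesssim\sum_{j\ge0}2^{-jq}\,4^j(j+1)^4\lesssim1,$$

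because $q>2$. ∎

Theorem 2 follows from $a=v-v_s/T$, (4.8), (4.9) and Proposition 9. ∎

## 6. Proof of Theorem 3

We need two more lemmas. Neither has a logarithmic loss.

**Lemma 10.** *Regard $w$ as a function of $(s,x)$. For $0<h\le2$,*

$$\iint|w(s+h,x)-w(s,x)|^2\,dx\,ds\lesssim h\,\mathfrak m .$$

*Proof.* If $h\le1/n$, the left side is at most $h^2\iint w_s^2\lesssim h^2n\mathfrak m\le h\mathfrak m$.

If $h\ge1/n$, apply (4.4) with $t'=e^{-2h}t$. Then $w(t)-w(t')=G_1+G_2$, where

$$G_1=U(t',t),\qquad G_2=(H_{t-t'}-1)w(t')+N(t',t).$$

By (4.2) and (4.5),

$$\|G_1\|_{L^1(\mu)}\le2h\|F\|_{L^1(\mu)}\lesssim h\mathfrak m,\qquad \|G_2\|_{L^2(\mu)}^2\lesssim(h+1/n)\mathfrak m.$$

Since $|G_1+G_2|\le2$, we have $|G_1+G_2|^2\le4|G_1|+4|G_2|^2$. Integrating gives the claim. ∎

Let $\Lambda=(-\Delta)^{1/2}$, $J_j=(1-4^j\Delta)^{-1}$ and $Q_j=2^j\Lambda J_j$. Each $J_j$ is convolution with a probability density.

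**Lemma 11.** *For $p\in\{1,\frac32,2\}$ and finitely supported sequences $(g_j)$ of vector-valued functions,*

$$
\Big\|V_q\Big(\sum_{i\ge j}Q_ig_i:j\in\mathbb Z\Big)\Big\|_p\lesssim\Big(\sum_j\|g_j\|_p^p\Big)^{1/p}.
$$

*Proof.* We have

$$
Q_0=\frac1{2\sqrt\pi}\int_0^\infty(1-H_\tau)J_0\,\tau^{-3/2}d\tau,\qquad(1-H_\tau)J_0=\int_0^\tau H_\sigma(1-J_0)\,d\sigma .
$$

The kernel of $(1-H_\tau)J_0$ thus has $L^1$ norm at most $2\min(1,\tau)$. By scaling, the kernels of all $Q_j$ have $L^1$ norm $\lesssim1$. This proves the case $p=1$.

For $p=2$, Minkowski's inequality and $q\ge2$ reduce the claim to scalar functions. Let $g=\sum_iQ_ig_i$. Given $\xi\neq0$, choose $l$ with $1\le2^l|\xi|<2$. The multiplier of $Q_i$ satisfies $\hat Q_i(\xi)\lesssim2^{-|i-l|}$. Hence

$$
\sum_i\hat Q_i(\xi)^2\Big(1+\sum_j\big(1_{i\ge j}-e^{-4^j|\xi|^2}\big)^2\Big)\lesssim\sum_i4^{-|i-l|}(1+|i-l|)\lesssim1 .
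$$

Cauchy–Schwarz and Plancherel give

$$\|g\|_2^2+\sum_j\Big\|\sum_{i\ge j}Q_ig_i-H_{4^j}g\Big\|_2^2\lesssim\sum_i\|g_i\|_2^2.$$

Lemma 4 now gives the case $p=2$. Marcinkiewicz interpolation gives $p=3/2$. ∎

**Proof of Theorem 3.** By polar coordinates and (3.1),

$$
R_{e^s}f=-\frac{c_n}n\int_s^\infty e^\sigma\nabla a\,d\sigma,\qquad c_n=\frac{2\Gamma(\frac{n+1}2)}{\sqrt\pi\,\Gamma(\frac n2)}\le\sqrt n .
$$

Substituting $a=v-v_s/T$ and integrating by parts gives

$$
\int_s^\infty e^\sigma\nabla a\,d\sigma=\frac{e^s\nabla v}T+\Big(1+\frac1T\Big)\int_s^\infty e^\sigma\nabla v\,d\sigma .
$$

Since $|\nabla(v-w)|\le1_{v\ge1}|\nabla v|$, we obtain

$$
V_q(R_rf)\lesssim n^{-1/2}V_q(T^{-1}Dv)+n^{-1/2}\int1_{v\ge1}\,e^s|\nabla v|\,ds+V_q(\mathcal R). \tag{6.1}
$$

Here, in the time variable of Section 4,

$$\mathcal R(t)=\int_t^\infty\tau^{1/2}\nabla w(\tau)\frac{d\tau}\tau .$$

We show that each term on the right of (6.1) exceeds $1$ only on a set of measure $\lesssim\mathfrak m$. For the first term this follows from Proposition 9, since $n^{-1/2}\log n\lesssim1$.

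**The second term.** Let

$$\Omega'=\Big\{x:\sup_s\int_s^{s+1}v(\sigma,x)\,d\sigma\le\tfrac12\Big\}.$$

We first show that $|\Omega'^c|\lesssim\mathfrak m$, by comparison with ergodic averages as in [StS]. Let $\gamma$ be a standard Gaussian vector in $\mathbb R^n$. With probability at least $1/2$ we have $n/2\le|\gamma|^2\le2n$. So for $t=r^2/n$,

$$
\frac1t\int_0^tH_\tau f\,d\tau=\mathbb E\,\frac1{t|\gamma|^2}\int_0^{\sqrt{2t}|\gamma|}S(\log\rho)\,\rho\,d\rho\ge\frac1{4r^2}\int_0^rS(\log\rho)\,\rho\,d\rho .
$$

By (K2), $\|\sup_s\int_s^{s+1}S\,d\sigma\|_{1,\infty}\lesssim\mathfrak m$. The function $a=n\int_0^\infty e^{-n\sigma}S(\cdot-\sigma)\,d\sigma$ is an average of $s$-translates of $S$, and hence so is $v$. Thus $|\Omega'^c|\lesssim\mathfrak m$.

For $\lambda\ge1$ let $w^\lambda=\psi(v/\lambda)$. This is the function $w$ associated with $f/\lambda$. If $x\in\Omega'$ and $v(s,x)\ge\lambda$, then

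$$w^\lambda(s,x)\ge1,\qquad\lambda\int_0^{1/\lambda}w^\lambda(s+h,x)\,dh\le\tfrac12.$$

Lemma 10, applied to $f/\lambda$, therefore gives

$$
\int_{\Omega'}\int1_{v\ge\lambda}\,ds\,dx\le4\lambda\int_0^{1/\lambda}\iint|w^\lambda(s+h)-w^\lambda(s)|^2\,dx\,ds\,dh\lesssim\lambda^{-2}\mathfrak m .
$$

Proposition 5, applied to $f/\lambda$, gives

$$\iint1_{v\le2\lambda}\,e^{2s}|\nabla v|^2\lesssim n\lambda\mathfrak m.$$

Apply Cauchy–Schwarz on $\{\lambda\le v<2\lambda\}$ and sum over $\lambda=2^k$:

$$
\int_{\Omega'}n^{-1/2}\int1_{v\ge1}\,e^s|\nabla v|\,ds\,dx\lesssim\sum_{k\ge0}2^{-k/2}\mathfrak m\lesssim\mathfrak m .
$$

Chebyshev's inequality handles the second term.

**The third term.** Fix $0\le\eta\in C_c^\infty((1/4,4))$ with $\sum_j\eta(4^{-j}\tau)=1$ for $\tau>0$. Put

$$
W_j=\int\eta(\tau)\tau^{1/2}w(4^j\tau)\frac{d\tau}\tau,\qquad d_j=W_j-W_{j+1},\qquad\omega_j=\int_{4^{j-1}}^{4^{j+1}}\tau^{1/2}|\nabla w|\frac{d\tau}\tau .
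$$

By (4.2), $\sum_j\|\omega_j\|_2^2\lesssim\mathfrak m$. Each of the quantities

$$V_1(\mathcal R;[4^j,4^{j+1}]),\qquad|2^j\nabla W_j|,\qquad\Big|\mathcal R(4^j)-\sum_{i\ge j}2^i\nabla W_i\Big|$$

is at most $\omega_j$. Also,

$$2\sum_{i\ge j}2^i\nabla d_i=\sum_{i\ge j}2^i\nabla W_i+2^j\nabla W_j.$$

So (2.1) gives

$$
V_q(\mathcal R)\lesssim\Big(\sum_j\omega_j^2\Big)^{1/2}+V_q\Big(\sum_{i\ge j}2^i\nabla d_i:j\in\mathbb Z\Big). \tag{6.2}
$$

We claim that $4^j\Delta d_j=F_j+G_j$, with

$$
\sum_j\Big(\|d_j\|_2^2+4^j\|\nabla d_j\|_2^2+\|F_j\|_1+\|G_j\|_2^2\Big)\lesssim\mathfrak m. \tag{6.3}
$$

The bounds for $d_j$ and $\nabla d_j$ follow from Lemma 10 and (4.2). For the Laplacian, put $\eta_1=\tau^{-1/2}\eta$. By (4.1),

$$
4^j\Delta W_j=-\int\eta_1(\tau)F(4^j\tau)\frac{d\tau}\tau+\int\eta_1'(\tau)Z(4^j\tau)\,d\tau-\int\eta_1'(\tau)w(4^j\tau)\,d\tau .
$$

By (4.2), the $L^1$ norms of the first term and the squared $L^2$ norms of the second sum over $j$ to $O(\mathfrak m)$. Since $\int\eta_1'=0$, the square of the third term is

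$$\lesssim\int_{1/4}^4\int_{1/4}^4|w(4^j\tau)-w(4^j\tau')|^2\frac{d\tau}\tau\frac{d\tau'}{\tau'} .$$

Summed in $j$ and integrated in $x$, this is $O(\mathfrak m)$ by Lemma 10. This proves (6.3).

Now use $J_l-J_{l+1}=-3\cdot4^l\Delta J_lJ_{l+1}$, and the strong convergence of $J_l$ to the identity as $l\to-\infty$. Telescoping gives, in $L^2$,

$$
2^j\Lambda d_j=Q_jd_j+\sum_{k\ge1}Q_{j-k}g_{j,k},\qquad g_{j,k}=-3\cdot2^{-k}J_{j-k+1}(4^j\Delta d_j). \tag{6.4}
$$

By Plancherel, $\|g_{j,k}\|_2\le2^j\|\nabla d_j\|_2$. Split $g_{j,k}=g^F_{j,k}+g^G_{j,k}$ according to $4^j\Delta d_j=F_j+G_j$. By (6.3),

$$
\sum_j\|g^G_{j,k}\|_2^2\lesssim4^{-k}\mathfrak m,\qquad\sum_j\|g^F_{j,k}\|_1\lesssim2^{-k}\mathfrak m,\qquad\sum_j\|g^F_{j,k}\|_2^2\lesssim\mathfrak m .
$$

The last bound uses $g^F_{j,k}=g_{j,k}-g^G_{j,k}$. Cauchy–Schwarz then gives

$$\sum_j\|g^F_{j,k}\|_{3/2}^{3/2}\lesssim2^{-k/2}\mathfrak m .$$

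By monotone convergence, we may restrict the last variation in (6.2) to finitely many indices. Apply $-R$ to (6.4), noting that $\nabla=-R\Lambda$ and that $R$ commutes with $Q_l$. Use (K3) and Lemma 11 with $p=2$ for the sequences $(Rd_j)_j$ and $(Rg^G_{j,k})_j$, and with $p=3/2$ for $(Rg^F_{j,k})_j$. The resulting norms are summable in $k$. Thus

$$V_q(\mathcal R)\le\Gamma_3+\Gamma_4,\qquad\|\Gamma_3\|_{3/2}^{3/2}+\|\Gamma_4\|_2^2\lesssim\mathfrak m .$$

Hence $|\{V_q(\mathcal R)>1\}|\lesssim\mathfrak m$, and the variation bound follows from (6.1).

Finally, $R_rf\to0$ pointwise as $r\to\infty$, so $\sup_r|R_rf|\le V_q(R_rf)$. This gives the maximal bound. ∎
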